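\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pen}{\mathfrak A}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\bf Sharp Global Gradient Estimates for Elliptic Systems in Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Omega$ be a bounded convex domain in $\R^3$. We prove that the Dirichlet problem in $\Omega$ for a symmetric second order elliptic system with small $\mathrm{BMO}$ coefficients satisfies the $W^{1,p}$ estimate for every $p\in[4/3,4]$, and we give a weighted version. This range is sharp: for each $p$ outside it, the estimate fails in the cube for some system with constant coefficients. In particular, $W^{2,2}$ regularity in convex domains is false for systems. For simple polytopes in $\R^n$, the sharp range is $[2(n-1)/n,\,2(n-1)/(n-2)]$ and, when $n\ge4$, solutions in the cube with smooth data can be unbounded. The estimates are derived, by a real-variable argument, from a weak reverse H\"older inequality. The exponent $4$ comes from a Fourier multiplier built from the characteristic function of a convex cone.
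\end{abstract}

\section{Introduction}

The integrability that the gradient of a weak solution inherits from the data depends on both the coefficients and the shape of the domain. For a single second order equation, convexity removes every restriction coming from the shape. The purpose of this article is to determine what convexity gives for systems.

Our starting point is the method used by S.~Yang, D.~Yang and W.~Yuan \cite{yyy} for scalar Robin problems, which goes back to Caffarelli and Peral \cite{cp} and Shen \cite{sh07}. A real-variable argument reduces weighted global estimates to a weak reverse H\"older inequality for local solutions with frozen coefficients. In convex domains, this inequality is then proved without the Bernstein type identity, which is not available for the Robin condition. That identity gives no sign for general systems either, and most of our work goes into finding a substitute.

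We begin with the notions needed to state the results.

\begin{definition}
Let $n\ge3$, $N\ge1$ and $\mu_0\in(0,1]$.
\begin{itemize}
\item[(i)] The class $\mathcal A$ consists of all symmetric linear maps $A$ of $\R^{N\times n}$ such that
\[
\mu_0|\xi|^2\le A\xi\cdot\xi\le\mu_0^{-1}|\xi|^2\qquad\text{for all }\xi\in\R^{N\times n}.
\]
\item[(ii)] A measurable $A:\R^n\to\mathcal A$ satisfies the \emph{$(\delta,R)$-$\mathrm{BMO}$ condition} if $\fint_B|A-\fint_BA|\le\delta$ for all balls $B$ of radius at most $R$. It belongs to $\mathrm{VMO}$ if, for each $\delta>0$, this holds with some $R>0$.
\item[(iii)] A \emph{simple polytope} is a bounded open convex polytope in $\R^n$ each of whose vertices lies on exactly $n$ facets. Cubes and simplices are examples.
\end{itemize}
\end{definition}

For $p\in(1,\infty)$ and $\mathbf f\in L^p(\Omega;\R^{N\times n})$, we consider the \emph{Dirichlet problem}
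\[
-\dv(A\nabla u)=\dv\mathbf f\ \text{ in }\Omega,\qquad u\in W^{1,p}_0(\Omega;\R^N).\tag*{$(D)_p$}
\]
It is \emph{uniquely solvable} if it has exactly one weak solution for each $\mathbf f$. In that case $\|\nabla u\|_{L^p(\Omega)}\le C\|\mathbf f\|_{L^p(\Omega)}$.

Let us review what is known. For the Laplace operator in a bounded convex domain, $(D)_p$ is uniquely solvable for all $p\in(1,\infty)$, and right-hand sides in $L^2$ give solutions in $W^{2,2}$ (see \cite{fr,gr}).

For symmetric systems in Lipschitz domains, Rellich identities give the range $|1/p-1/2|<1/(2n)+\varepsilon$, which is $3/2-\varepsilon<p<3+\varepsilon$ when $n=3$ (see \cite{dkv,gss}). The corresponding bound for singularities in Lipschitz cones is due to Kozlov and Maz'ya \cite{km88}.

For systems and higher order equations in convex domains, better results are known in the plane (see \cite{km01} and \cite[Chapter 8]{kmr}) and for particular operators. These include the bilaplacian, treated by Mayboroda and Maz'ya \cite{mm}, and the Lam\'e and Stokes systems in convex polyhedra (see \cite{da,mr}). For recent work and questions on the Stokes system in general convex domains, see \cite{gs,sh26,to}. For general symmetric systems with $n\ge3$, it has been open, as far as we know, whether the scalar theory in convex domains remains true, and even whether convexity enlarges the Lipschitz range at all.

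We settle this problem in dimension three, and for simple polytopes in every dimension. Let
\[
p_n:=\frac{2(n-1)}{n-2},\qquad\text{so that}\qquad p_3=4.
\]
Given an open convex set $G$ and a ball $B$, a \emph{local solution in $(G,B)$} is a function $v\in W^{1,2}(B;\R^N)$ which vanishes almost everywhere on $B\setminus G$ and satisfies $\dv(A\nabla v)=0$ in $B\cap G$ for some constant $A\in\mathcal A$.

\begin{theorem}\label{t1}
Let $\Omega$ be either a bounded convex domain in $\R^3$ or a simple polytope in $\R^n$ with $n\ge3$. Then there exist $q>p_n$ and $r_0,C>0$, depending only on $\Omega$, $N$ and $\mu_0$, such that, for any ball $B$ of radius at most $r_0$ and any local solution $v$ in $(\Omega,2B)$,
\begin{equation}\label{rh}
\Big(\fint_B|\nabla v|^q\Big)^{1/q}\le C\Big(\fint_{2B}|\nabla v|^2\Big)^{1/2}.
\end{equation}
\end{theorem}

The main step is to exclude certain homogeneous solutions in a convex cone $K\subset\R^3$. A solution translated by a vector of $K$ is an admissible test function, a fact which underlies the estimates in Lipschitz domains (see \cite{sa}). We superpose all these translations by means of the Fourier multiplier $(\int_Ke^{-\zeta\cdot x}\,dx)^{1/2}$. Its argument is controlled because the chord length of a planar convex set is a concave function.

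In the next theorem, $A_t$ and $RH_t$ denote the Muckenhoupt and the reverse H\"older classes of weights on $\R^n$.

\begin{theorem}\label{t2}
Let $\Omega$ be as in Theorem \ref{t1}. Then there exists a $q_0>p_n$, depending only on $\Omega$, $N$ and $\mu_0$, with the following properties.
\begin{itemize}
\item[\rm(i)] For any $p\in(q_0',q_0)$, there exists a $\delta_0>0$ such that $(D)_p$ is uniquely solvable whenever $A$ satisfies the $(\delta_0,R)$-$\mathrm{BMO}$ condition for some $R>0$.
\item[\rm(ii)] For any $p\in(2,q_0)$ and $w\in A_{p/2}\cap RH_{(q_0/p)'}$, there exists a $\delta_0>0$ such that, under the same condition on $A$, the solution of $(D)_2$ with $\mathbf f\in L^p_w(\Omega)$ satisfies
\[
\|\nabla u\|_{L^p_w(\Omega)}\le C\|\mathbf f\|_{L^p_w(\Omega)},
\]
where $C$ depends only on $\Omega$, $N$, $\mu_0$, $p$, $w$ and $R$.
\end{itemize}
In particular, both conclusions hold for $A\in\mathrm{VMO}$.
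\end{theorem}

The exponent $p_n$ cannot be increased, even in the cube.

\begin{theorem}\label{t3}
Let $n\ge3$, $\Omega\subset\R^n$ be a simple polytope with a vertex at the origin, and $\sigma>\frac n{2(n-1)}$. Then there exist $N$, $\mu_0$, a constant $A\in\mathcal A$, $\Phi\in C_c^\infty(\Omega;\R^N)$ and $c>0$ such that the solution $u\in W^{1,2}_0(\Omega;\R^N)$ of $-\dv(A\nabla u)=\Phi$ satisfies, for all small $r$,
\begin{equation}\label{low}
\int_{\Omega\cap B(0,r)}|\nabla u|^2\ge cr^{2\sigma}.
\end{equation}
Consequently, for any $p\in(1,\infty)\setminus[p_n',p_n]$, there is a symmetric elliptic system with real constant coefficients for which $(D)_p$ is not uniquely solvable in $\Omega$.
\end{theorem}

The proof of Theorem \ref{t3} reverses that of Theorem \ref{t1}. If no such system existed, a separation argument would produce a holomorphic multiplier, and the mean value property of its argument rules this out.

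\begin{remark}
\begin{itemize}
\item[(i)] We have no control of $N$ or $\mu_0$ in Theorem \ref{t3}. A particular system, such as that of elasticity, may well have a larger range.
\item[(ii)] When $n\ge4$, the sharp range for arbitrary convex domains is not determined here. Its upper endpoint lies between $2n/(n-1)$ and $p_n$.
\end{itemize}
\end{remark}

The remainder of the article is arranged in the following way. Section \ref{s2} states three applications, which are proved in Section \ref{s7}. Section \ref{s3} reduces \eqref{rh} to a question on cones, and Section \ref{s4} answers that question. Theorems \ref{t1} and \ref{t2} are proved in Section \ref{s5}, and Theorem \ref{t3} in Section \ref{s6}.

We end with some notation. We write $f\lesssim g$ when $f\le Cg$ with $C$ independent of the main parameters, $B_r:=B(0,r)$, and $p'$ for the conjugate exponent of $p$. Inner products are linear in the first variable. A \emph{cone} is always an open convex cone, different from $\emptyset$ and $\R^n$, with vertex $0$. For $1\le k\le n$, we let $K_k:=(0,\infty)^k\times\R^{n-k}$.

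\section{Several applications of Theorems \ref{t2} and \ref{t3}}\label{s2}

The first application concerns anisotropic elasticity, where the tensor is positive only on symmetric matrices.

\begin{corollary}\label{c1}
Let $N=n$. Theorem \ref{t2} remains true if each $A(x)$ is symmetric, vanishes on skew-symmetric matrices, and satisfies $\mu_0|\xi|^2\le A(x)\xi\cdot\xi\le\mu_0^{-1}|\xi|^2$ for symmetric matrices $\xi$.
\end{corollary}

The second one identifies the universal H\"older exponent in dimension three.

\begin{corollary}\label{c2}
Let $\Omega\subset\R^3$ be a bounded convex domain, $A\in\mathrm{VMO}$ and $\mathbf f\in L^\infty(\Omega)$. Then the solution of $(D)_2$ belongs to $C^{0,1/4}(\overline\Omega)$. This statement is false with any larger exponent in place of $1/4$.
\end{corollary}

Finally, two classical properties of scalar equations do not extend to systems in convex domains.

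\begin{corollary}\label{c3}
Let $\Omega:=(0,1)^n$.
\begin{itemize}
\item[\rm(i)] If $n\ge3$, there are a symmetric elliptic system with real constant coefficients and a right-hand side in $C_c^\infty(\Omega)$ for which the solution in $W_0^{1,2}(\Omega)$ does not belong to $W^{2,2}(\Omega)$.
\item[\rm(ii)] If $n\ge4$, some such system has an unbounded $W^{1,2}$ solution with zero right-hand side whose boundary values are those of a function in $C^\infty(\R^n)$. Thus the Agmon--Miranda maximum principle fails.
\end{itemize}
\end{corollary}

\section{A localization argument}\label{s3}

In this section, we show how information on cones leads to \eqref{rh}. We first recall the operator pencil of Kondrat'ev (see \cite{ko,kmr}).

Let $K\subset\R^n$, $n\ge2$, be a cone, $\Sigma:=K\cap S^{n-1}$ and $X:=W^{1,2}_0(\Sigma;\C^N)$. Let $A$ be a constant positive definite Hermitian map of $\C^{N\times n}$. For $U\in X$ and $s\in\C$, put $U_s(x):=|x|^{1-n/2+s}U(x/|x|)$, extended by zero outside $K$. Define $\pen(s):X\to X^*$, where $X^*$ is the antidual, by
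\[
\langle\pen(s)U,V\rangle:=\int_\Sigma A\nabla U_s\cdot\overline{\nabla V_{-\bar s}}.
\]
This is a quadratic polynomial in $s$. Testing with $g(|x|)V_{-\bar s}$, where $g\in C_c^\infty(0,\infty)$, shows that $\pen(s)U=0$ if and only if $\dv(A\nabla U_s)=0$ in $K$. If this holds with $U\ne0$, then $s$ is called an \emph{eigenvalue}. Let
\[
\sigma(K,A):=\inf\{\re s:\ s\text{ is an eigenvalue and }\re s\ge0\}.
\]
This number is unchanged when a linear change of variables is applied to $K$ and $A$.

If $g$ is homogeneous of degree $-n$, then $xg(x)$ is divergence free. Hence $\int_\Sigma g$ is the flux of $xg$ through any cross-section of $K$. We use this below without comment.

\begin{lemma}\label{l31}
\begin{itemize}
\item[\rm(i)] Each $\pen(s)$ is Fredholm of index zero. The eigenvalues are isolated, are symmetric under $s\mapsto-\bar s$, and satisfy $\re s\neq0$ and $|\im s|\le C|\re s|$, where $C$ depends only on the ellipticity of $A$.
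\item[\rm(ii)] Let $0<\sigma<\sigma(K,A)$ and $v$ be a local solution in $(K,B_R)$ with coefficient $A$. Then $\|v\|_{L^2(B_r)}=o(r^{1+\sigma})$ as $r\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
For $s=\sigma+i\tau$, we have $\nabla U_s=\nabla U_{i\tau}+\sigma U\otimes x$ on $\Sigma$. Therefore
\begin{equation}\label{gar}
\re\langle\pen(s)U,U\rangle\ge c\|\nabla_\Sigma U\|_2^2+(c\tau^2-C\sigma^2)\|U\|_2^2.
\end{equation}
Moreover, $\pen(s)-\pen(0)$ is compact and $\pen(s)^*=\pen(-\bar s)$. Together with the analytic Fredholm theorem, this gives (i).

For (ii), take a radial $\chi\in C_c^\infty(B_R)$ equal to $1$ near $0$, and write $\chi v=|x|^{1-n/2}W(\log|x|,x/|x|)$. By the Poincar\'e inequality on $\Sigma$, $W\in L^2(\R\times\Sigma)$. Its transform $\widetilde W(s):=\int e^{-st}W\,dt$ satisfies $\pen(s)\widetilde W(s)=\widetilde g(s)$ on $\re s=0$, where $g\in L^2(\R\times\Sigma)$ has compact support in $t$. By (i) and \eqref{gar}, $\pen(s)^{-1}$ is holomorphic and uniformly bounded on $L^2(\Sigma)$ for $0\le\re s\le\sigma$. The Paley--Wiener theorem gives $e^{-\sigma t}W\in L^2$, that is, $|x|^{-1-\sigma}\chi v\in L^2$.
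\end{proof}

\begin{lemma}\label{l32}
Let $T_\varepsilon(s)$, $\varepsilon\ge0$, be holomorphic families of bounded operators near a closed disc $\Delta$, with $T_\varepsilon\to T_0$ in norm, uniformly on $\Delta$. If $T_0$ is invertible on $\partial\Delta$ but not at the center, then, for all small $\varepsilon$, $T_\varepsilon$ fails to be invertible at some point of $\Delta$.
\end{lemma}

\begin{proof}
Otherwise, along a sequence $\varepsilon\to0$, the maximum principle bounds $T_\varepsilon^{-1}$ uniformly at the center. Then $T_0$ is invertible there.
\end{proof}

Next we pass from cones to sets which are close to cones at most scales. Let $\mathcal K$ be a family of cones whose indicator functions form a compact subset of $L^1(B_1)$. For an open convex set $G$ with $0\in\partial G$, a radius $r$ is called \emph{$\eta$-good} if $|(r^{-1}G\,\triangle\,K)\cap B_1|\le\eta$ for some $K\in\mathcal K$.

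\begin{lemma}\label{l33}
Let $\kappa\in(0,n/2)$, and assume that $\sigma(K,A)>n/2-\kappa$ for all $K\in\mathcal K$ and $A\in\mathcal A$. Then there exist $\eta>0$ and $\kappa'\in(0,\kappa)$ with the following property. If every sequence $r_j\le R$ with $r_{j+1}\le r_j/2$ has at most $J$ terms that are not $\eta$-good, then every local solution $v$ in $(G,B_R)$ satisfies
\begin{equation}\label{dec}
\Big(\fint_{B_\rho}|\nabla v|^2\Big)^{1/2}\le C\Big(\frac R\rho\Big)^{\kappa'}\Big(\fint_{B_R}|\nabla v|^2\Big)^{1/2},\qquad0<\rho\le R,
\end{equation}
where $C$ depends only on $\mathcal K$, $\mathcal A$, $\kappa$ and $J$.
\end{lemma}

\begin{proof}
Let $e(r):=r^{-1}(\fint_{B_r}|v|^2)^{1/2}$. We claim that, if $\eta$ is small and $r\le R$ is $\eta$-good, then
\begin{equation}\label{step}
e(\theta r)\le\tfrac12\theta^{-\kappa}e(r)\qquad\text{for some }\theta\in[\eta,1/2].
\end{equation}
Otherwise there are counterexamples $(G_j,A_j,v_j)$ with $\eta=1/j$, $r=1$ and $e(1)=1$. Along a subsequence, $G_j\to K\in\mathcal K$ in $L^1(B_1)$ and $A_j\to A$. By the Caccioppoli inequality, we may also assume that $v_j\to v$ weakly in $W^{1,2}(B_{3/4})$ and strongly in $L^2(B_{3/4})$. By convexity, each compact subset of $K\cap B_1$ lies in $G_j$ for large $j$. Thus $v$ is a local solution in $(K,B_{3/4})$ with $e(\theta)\ge\frac12\theta^{-\kappa}$ for all $\theta\le1/2$. This contradicts Lemma \ref{l31}(ii).

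Starting from $R$, apply \eqref{step} at good radii and halve the radius otherwise. This gives $e(\rho)\lesssim(R/\rho)^{\kappa'}e(R)$ if $\eta^{\kappa-\kappa'}\ge1/2$. Since $v$ vanishes on a half of $B_R$, the Caccioppoli and the Poincar\'e inequalities yield \eqref{dec}.
\end{proof}

We say that $B$ \emph{has property $(\mathrm H_q)$} for $G$ if \eqref{rh} holds for all local solutions in $(G,2B)$. Balls with $2B\cap\partial G=\emptyset$ have this property for every $q$, by interior estimates. The next lemma removes a singular set.

\begin{lemma}\label{l34}
Let $G$ be open and convex. Let $S\subset\partial G$ be an affine subspace of codimension $k$, or let $S:=\partial G$ and $k:=1$. Let $B$ be a ball of radius $r$, and put $d(y):=\min\{\dist(y,S),r/4\}$. Assume that $0<\kappa'q<k$, $c\in(0,1/2]$, and that, with uniform constants,
\begin{itemize}
\item[\rm(a)] $B(y,c\,d(y))$ has property $(\mathrm H_q)$ for every $y\in B\setminus S$;
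\item[\rm(b)] \eqref{dec} holds for concentric balls centered on $S$ and contained in $2B$.
\end{itemize}
Then $B$ has property $(\mathrm H_q)$, with a constant depending only on $n$, $q$, $\kappa'$, $c$ and the constants in {\rm(a)} and {\rm(b)}.
\end{lemma}

\begin{proof}
Normalize $\fint_{2B}|\nabla v|^2=1$. For $y\in B\setminus S$,
\[
\fint_{B(y,d(y))}|\nabla v|^2\lesssim(r/d(y))^{2\kappa'}.
\]
This is trivial if $d(y)=r/4$. Otherwise it follows from (b) at the point of $S$ nearest to $y$, with radii $2d(y)$ and $r/2$. Cover $B\setminus S$ by balls $B^i:=B(y_i,c\,d(y_i))$, $y_i\in B\setminus S$, such that the balls $\frac15B^i$ are disjoint. By (a),
\[
\int_B|\nabla v|^q\lesssim\sum_i|B^i|\Big(\frac r{d(y_i)}\Big)^{\kappa'q}\lesssim\int_{2B}\Big(\frac rd\Big)^{\kappa'q}\lesssim r^n,
\]
because $|\{y\in2B:\dist(y,S)<t\}|\lesssim t^kr^{n-k}$.
\end{proof}

\section{Homogeneous solutions in convex cones}\label{s4}

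Throughout this section, $A\in\mathcal A$ is constant. We begin with orthants. The case $k=2$ below is known (see \cite[Chapter 8]{kmr}).

\begin{lemma}\label{l41}
We have $\sigma(K_k,A)\ge n/2$ for $k\in\{1,2\}$, and $\sigma(K_k,A)>n/2-k/p_k$ for $3\le k\le n$.
\end{lemma}

\begin{proof}
\emph{Case 1)} $n=k\ge2$. Since $k/2-k/p_k=\frac k{2(k-1)}$, by Lemma \ref{l31}(i) it suffices to exclude eigenvalues $s=-\sigma+i\tau$ for which $a:=2\sigma/k$ satisfies $0<a<1$ and $a\le1/(k-1)$. By conjugation, we may assume that $\tau\ge0$.

Let $u=U_s$ be a solution and $F:=A^{1/2}\nabla u$. Note that $u\in W^{1,1}_{\rm loc}(\R^k)$. Put $\varpi(x):=x_1\cdots x_k$, and let $I$ be the convolution with $\Gamma(a)^{-k}\varpi^{a-1}\mathbf 1_{K_k}$. The functions on $K_k$ that are homogeneous of degree $-k/2+i\tau$ form a Hilbert space under the norm of $L^2(\Sigma)$. This space contains $H:=\varpi^{a/2}F$, and the operators
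\[
\mathcal U_tH(x):=\varpi(t)^{1/2}H(t_1x_1,\dots,t_kx_k),\qquad t\in K_k,
\]
form a unitary group on it. A change of variables gives
\[
\varpi^{-a/2}IF=\Gamma(a)^{-k}\int_{(0,1)^k}\prod_{j}(1-t_j)^{a-1}t_j^{-(1+a)/2}\;\mathcal U_tH\,dt,
\]
and the integral converges absolutely. Thus $A^{1/2}\nabla Iu=IF\in L^2(\Sigma)$. Since $Iu$ vanishes outside $K_k$, we have $Iu=V_{-\bar s}$ for some $V\in X$. Hence $\int_\Sigma IF\cdot\overline F=0$.

By the spectral theorem, $\langle\mathcal U_tH,H\rangle=\int\prod_jt_j^{i\eta_j}\,d\mu(\eta)$ for a finite measure $\mu\ge0$. This measure is carried by $\{\sum_j\eta_j=\tau\}$, because of the homogeneity of $H$. We obtain
\begin{equation}\label{gam}
\int\prod_{j=1}^k\frac{\Gamma(\frac{1-a}2+i\eta_j)}{\Gamma(\frac{1+a}2+i\eta_j)}\,d\mu(\eta)=0.
\end{equation}
By the reflection formula, the $j$th factor is a positive multiple of $1/\cos(\frac{\pi a}2-i\pi\eta_j)$. Its argument is therefore $-\phi(\eta_j)$, where
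\[
\phi(t):=\arctan\big(\tan\tfrac{\pi a}2\,\tanh\pi t\big)
\]
is odd and increasing, and $|\phi|<\pi a/2$. The two largest $\eta_j$ have a non-negative sum, so
\[
-(k-2)\frac{\pi a}2\le\sum_j\phi(\eta_j)<k\frac{\pi a}2.
\]
This half-open interval has length $(k-1)\pi a\le\pi$. Thus \eqref{gam} forces $\mu=0$, and $u=0$.

\emph{Case 2)} $k<n$. Let $u=U_s\ne0$ be a solution with $\re s>0$, so that $u\in W^{1,2}_{\rm loc}(\R^n)$. By difference quotients and the Caccioppoli inequality, all derivatives of $u$ in $x_{k+1},\dots,x_n$ are homogeneous solutions in $W^{1,2}_{\rm loc}(\R^n)$. Those of high order vanish, since their degree is too negative. A non-zero one of maximal order is a homogeneous solution in $(0,\infty)^k$ with locally finite energy. The real part $\lambda$ of its degree is at most $1-n/2+\re s$. Clearly $\lambda=1$ if $k=1$. By Case 1), $\lambda\ge1$ if $k=2$, and $\lambda>1-k/p_k$ if $k\ge3$. The lemma follows.
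\end{proof}

For the rest of this section, $n=3$. A convex set $G$ is called \emph{$\varepsilon$-cylindrical} in a ball if there is a unit vector $e$ such that $|e\cdot\nu|\le\varepsilon$ for all outer unit normals $\nu$ at points of $\partial G$ in that ball. The count of scales in the next proof is familiar from quantitative stratification (see \cite{cn}).

\begin{lemma}\label{l42}
Let $G\subset\R^3$ be a bounded convex domain or a cone. Then there exists an $\varepsilon>0$ such that all balls $B$ of radius at most $1$, with $G$ $\varepsilon$-cylindrical in $2B$, have property $(\mathrm H_5)$ with a uniform constant.
\end{lemma}

\begin{proof}
For $z\in\partial G$, the density $\Theta(r):=|G\cap B(z,r)|/|B_r|$ is non-increasing in $r$. For $r\le2$, it is at least some $c_0>0$ independent of $z$. Let $\mathcal K$ be the compact family of all cones of density at least $c_0$ which are invariant under the translations along some line. These are linear images of $K_1$ or $K_2$. By Lemma \ref{l41}, Lemma \ref{l33} applies with $\kappa=1/6$ and provides $\eta$.

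We claim that, for small $\varepsilon$, a radius $r$ is $\eta$-good for $G-z$ whenever $B(z,r)\subset2B$ and $\Theta(r/2)-\Theta(r)\le\varepsilon$. If not, let $\varepsilon\to0$ and let $G_\infty$ be a limit of the corresponding convex sets $r^{-1}(G-z)\cap B_1$. The open convex sets $\frac12G_\infty\subset G_\infty\cap B_{1/2}$ have the same measure, so they coincide. Thus $G_\infty=K\cap B_1$ for a cone $K$. At each point of $\partial K\cap B_1$ with a unique normal, this normal is a limit of normals of the approximating sets, so it is orthogonal to the limit $e$ of their directions. Hence $\partial_e\mathbf 1_K=0$ and $K\in\mathcal K$, a contradiction.

By the claim and the monotonicity of $\Theta$, Lemma \ref{l33} applies at every $z\in\partial G\cap 2B$ with $J\le1/\varepsilon$. Lemma \ref{l34} with $S=\partial G$ and $q=5$ completes the proof.
\end{proof}

We now turn to the multiplier. Let $\omega\subset\R^2$ be a bounded convex domain. For $\theta\in S^1$, let $(a_\theta,b_\theta)$ be the range of $\theta\cdot y$ on $\omega$, and put
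\[
\varphi_\theta(z):=\int_\omega(z-\theta\cdot y)^{-3}\,dy,\qquad z\in\C\setminus[a_\theta,b_\theta].
\]
We often omit $\theta$ from $a_\theta$ and $b_\theta$. A superscript $\pm$ denotes the limit at $t\in\R$ from the upper or the lower half-plane. For polygons, part (i) below is closely related to the hyperbolicity of the adjoint curve (see \cite{kp}).

\begin{lemma}\label{l43}
The function $\varphi_\theta$ has no zeros. Let $m_\theta$ be its square root on $\C\setminus(-\infty,b]$ that is positive on $(b,\infty)$.
\begin{itemize}
\item[\rm(i)] For almost every $t$, $m_\theta^+(t)=|m^+_\theta(t)|e^{-i\vartheta}$, where $\vartheta=0$ if $t>b$, $\vartheta\in[\pi/2,\pi]$ if $a<t<b$, and $\vartheta=3\pi/2$ if $t<a$.
\item[\rm(ii)] The function $m_\theta^*(t):=\sup_{\varepsilon>0}|m_\theta(t+i\varepsilon)|$ is integrable on $\R\times S^1$.
\end{itemize}
\end{lemma}

\begin{proof}
The length of the chord $\omega\cap\{\theta\cdot y=t\}$ is positive and concave on $(a,b)$. It therefore equals $\int_{[a,b]}T_c(t)\,d\mu(c)$ for a finite positive measure $\mu$, where $T_c$ is the tent function on $[a,b]$ with apex over $c$ and integral $1$. By the integral formula for second divided differences,
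\[
\int T_c(t)(z-t)^{-3}\,dt=\frac1{(z-a)(z-b)(z-c)}.
\]
Thus
\begin{equation}\label{rep}
\varphi_\theta(z)=\frac{\mathcal C\mu(z)}{(z-a)(z-b)},\qquad\text{where}\quad\mathcal C\mu(z):=\int\frac{d\mu(c)}{z-c}.
\end{equation}
Since $\mathcal C\mu$ maps the upper half-plane into the lower one, $\varphi_\theta$ has no zeros and (i) holds.

For (ii), by the symmetry $\theta\mapsto-\theta$, it suffices to consider $t\ge(a+b)/2$. For $d>0$, let $E_d$ be the set of such $t$ with $d\le|t-b|\le2d$. On $E_d$, we have $|t-a|\gtrsim b+d-a$. For $\re z\in E_d$, the part of $\mu$ on $\{c<b-4d\}$ contributes $O(\mathcal C\mu(b+d))$ to $\mathcal C\mu(z)$. The remaining part has mass at most $5d\,\mathcal C\mu(b+d)$. To it we apply the weak type $(1,1)$ estimate for the maximal Cauchy integral and Kolmogorov's inequality. By \eqref{rep}, we obtain
\begin{equation}\label{shell}
\int_{E_d}m_\theta^*(t)\,dt\lesssim d\,\varphi_\theta(b_\theta+d)^{1/2}.
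\end{equation}

To average in $\theta$, regard $\theta$ as an angle and consider the cap $\omega_{\theta,h}:=\{y\in\omega:\theta\cdot y>b_\theta-h\}$, where $0<h<1$. For $y$ in this cap and $\delta:=\sqrt h$,
\[
\pm\sin\delta\;\theta^\perp\cdot y\le b_{\theta\pm\delta}-\cos\delta\,(b_\theta-h).
\]
Hence
\[
|\omega_{\theta,h}|\le\frac h{\sin\delta}\big(b_{\theta+\delta}+b_{\theta-\delta}-2b_\theta\cos\delta+2h\big),
\]
and so $\int_{S^1}|\omega_{\theta,h}|\,d\theta\lesssim h^{3/2}$. This bound is trivial for $h\ge1$. Therefore
\[
\int_{S^1}\varphi_\theta(b_\theta+d)\,d\theta=3\int_0^\infty\!\!\int_{S^1}\frac{|\omega_{\theta,h}|}{(d+h)^4}\,d\theta\,dh\lesssim\min\{d^{-3/2},d^{-3}\}.
\]
By the H\"older inequality, the integral of \eqref{shell} over $S^1$ is $O(\min\{d^{1/4},d^{-1/2}\})$. Summing over dyadic $d$ proves (ii).
\end{proof}

\begin{theorem}\label{t44}
For every cone $K\subset\R^3$ and every $A\in\mathcal A$, $\sigma(K,A)>3/4$.
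\end{theorem}

\begin{proof}
If $\overline K$ contains a line, this follows from Lemma \ref{l41}. Otherwise, after a rotation,
\[
K=\{(x_0,x_0y):\ x_0>0,\ y\in\omega\}
\]
with $\omega$ as above. In Steps 1 to 3, we show that a solution $u=U_s$ with $s=-3/4+i\tau$ must vanish.

\emph{Step 1. The Laplace transform.} The function $F:=A^{1/2}\nabla u$ is homogeneous of degree $-9/4+i\tau$, so $F\in L^1(\R^3)+L^2(\R^3)$. A normal at $x\in\partial K$ is orthogonal to $x$. Thus $K$ is $\varepsilon$-cylindrical in a small ball about any $x\ne0$. By Lemma \ref{l42} and homogeneity, $F(1,\cdot)\in L^5(\omega)$.

Let $\gamma:=3/4+i\tau$ and, with the principal power,
\[
f_\theta(z):=\int_\omega F(1,y)(z-\theta\cdot y)^{-\gamma}\,dy,\qquad z\in\C\setminus(-\infty,b_\theta].
\]
Since $\frac34\cdot\frac54<1$, the H\"older inequality shows that $f_\theta(z)$ is bounded in $(\theta,z)$, and the limits $f_\theta^\pm(t)$ exist.

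Let $K^*$ be the interior of the dual cone of $K$. For $\zeta=(\zeta_0,\zeta')$ in the tube $K^*+i\R^3$, let
\[
\mathcal LF(\zeta):=\int_KF(x)e^{-\zeta\cdot x}\,dx=\Gamma(\gamma)\int_\omega F(1,y)(\zeta_0+\zeta'\cdot y)^{-\gamma}\,dy
\]
and
\[
\varphi(\zeta):=\frac12\int_Ke^{-\zeta\cdot x}\,dx=\int_\omega(\zeta_0+\zeta'\cdot y)^{-3}\,dy.
\]
Up to a constant, $\varphi$ is the Koszul--Vinberg characteristic function of $K$ (see \cite{vi}). For $\zeta=\eta+i\xi$, it is a positive multiple of the integral of $(1+i\xi\cdot x)^{-3}$ over the planar convex set $K\cap\{\eta\cdot x=1\}$. By Lemma \ref{l43}, $\varphi$ has no zeros in the tube. Let $m$ be its square root that is positive on $K^*$.

Put $e_0:=(1,0,0)$. For either choice of sign, use the coordinates $\xi=\mp\rho(t,-\theta)$, with $\rho>0$, $t\in\R$ and $\theta\in S^1$. Then $d\xi=\rho^2\,d\rho\,dt\,d\theta$. Since $\widehat F$ is the limit of $\mathcal LF(\varepsilon e_0+i\,\cdot)$ as $\varepsilon\to0$, we find that
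\begin{equation}\label{coord}
|\widehat F(\xi)|^2=c_\pm\rho^{-3/2}|f_\theta^\pm(t)|^2,\qquad m(\varepsilon e_0+i\xi)=c_\pm'\rho^{-3/2}m_\theta(t\pm i\varepsilon/\rho),
\end{equation}
with non-zero constants $c_\pm$ and $c'_\pm$.

\emph{Step 2. Orthogonality.} Let $\psi\in C_c^\infty(K)$. Then $\psi*u$ is smooth and supported in $K$, and both $\nabla(\psi*u)$ and $(\psi*u)/|x|$ belong to $L^2$. After a cut-off at infinity, it may be used as a test function. This gives $\int(\psi*F)\cdot\overline F=0$, that is,
\begin{equation}\label{orth}
\int_{\R^3}\widehat\psi\,|\widehat F|^2\,d\xi=0.
\end{equation}
By density, \eqref{orth} holds for all Schwartz functions $\psi$ supported in $\overline K$.

Fix $\chi\in C_c^\infty(K)$ with integral $1$, and let $\Lambda(\xi):=\widehat\chi(\xi)-\widehat\chi(2\xi)$. For $\xi\ne0$, we have $\int_0^\infty\Lambda(\rho\xi)\,d\rho/\rho=\log2$, and $\int_0^\infty|\Lambda(\rho\xi)|\,d\rho/\rho$ is bounded in $\xi$. The function $m(\varepsilon e_0+\zeta)$ is holomorphic and bounded within a fixed distance of the closed tube. By the Paley--Wiener theorem, we may take $\widehat\psi(\xi)=m(\varepsilon e_0+i\xi)\Lambda(\xi)$ in \eqref{orth}.

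Now insert \eqref{coord} and let $\varepsilon\to0$. Lemma \ref{l43}(ii) and the boundedness of $f_\theta$ justify dominated convergence. Integrating in $\rho$, and using $m_\theta^-=\overline{m_\theta^+}$, we obtain
\begin{equation}\label{two}
\iint m_\theta^+(t)\,|f_\theta^\pm(t)|^2\,dt\,d\theta=0\qquad\text{for both signs}.
\end{equation}

\emph{Step 3. Two opposite inequalities.} For $t<a$, we have $f_\theta^\pm=e^{\mp i\pi\gamma}g_\theta$, where $g_\theta(t):=\int_\omega F(1,y)(\theta\cdot y-t)^{-\gamma}\,dy$. Let $d\lambda:=|m_\theta^+(t)|\,dt\,d\theta$ and
\[
\mathrm I:=\iint_{t>b}|f_\theta|^2\,d\lambda,\qquad\mathrm{II}:=\iint_{t<a}|g_\theta|^2\,d\lambda.
\]
By Lemma \ref{l43}(i), the real and the imaginary parts of \eqref{two} read
\[
\iint_{a<t<b}|\cos\vartheta|\,|f_\theta^\pm|^2\,d\lambda=\mathrm I,\qquad\iint_{a<t<b}\sin\vartheta\,|f_\theta^\pm|^2\,d\lambda=e^{\pm2\pi\tau}\,\mathrm{II}.
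\]
Since $\sin\vartheta\ge0$ and $|\cos\vartheta|+\sin\vartheta\ge1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{up}
\iint_{a<t<b}|f_\theta^+||f_\theta^-|\,d\lambda\le\mathrm I+\mathrm{II}.
\end{equation}

On the other hand, let $\ell(z):=(2z-a-b)/(b-a)$ and
\[
\Psi_\theta(z):=\ell(z)\,m_\theta(z)\,f_\theta(z)\cdot\overline{f_\theta(\bar z)}.
\]
This function is holomorphic in the upper half-plane and is $O(|z|^{-2})$ at infinity. By Cauchy's theorem and Lemma \ref{l43}(ii), $\int_\R\Psi_\theta^+\,dt=0$ for almost every $\theta$. For $t>b$, $\Psi_\theta^+=|\ell||m^+_\theta||f_\theta|^2$. For $t<a$,
\[
\Psi_\theta^+=\ell\,e^{-3\pi i/2}|m_\theta^+|\,e^{-i\pi(\gamma+\bar\gamma)}|g_\theta|^2=|\ell||m_\theta^+||g_\theta|^2.
\]
As $|\ell|<1$ on $(a,b)$, it follows that
\[
\iint_{t>b}|\ell||f_\theta|^2\,d\lambda+\iint_{t<a}|\ell||g_\theta|^2\,d\lambda\le\iint_{a<t<b}|f_\theta^+||f_\theta^-|\,d\lambda.
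\]
Since $|\ell|>1$ outside $[a,b]$, this and \eqref{up} force $f_\theta(t)=0$ for $t>b_\theta$. Thus $\mathcal LF$ vanishes on $K^*$, and hence on the tube. So $F=0$ and $u=0$.

\emph{Step 4. Homotopy.} We finish by a continuity argument, as in \cite{km88}. Let $A_t:=(1-t)\,\mathrm{Id}+tA\in\mathcal A$, and let $E$ be the set of $t\in[0,1]$ for which $A_t$ has an eigenvalue with $|\re s|\le3/4$. By Lemma \ref{l31}(i), $E$ is closed. By Steps 1 to 3, no eigenvalue lies on the lines $|\re s|=3/4$, so $E$ is open by Lemma \ref{l32}. For $t=0$, the eigenvalues satisfy $s^2=\lambda+1/4$, where $\lambda$ is a Dirichlet eigenvalue of $\Sigma$. Since $\Sigma$ lies in a hemisphere, $\lambda\ge2$, and so $0\notin E$. Hence $E$ is empty, and Lemma \ref{l31}(i) gives $\sigma(K,A)>3/4$.
\end{proof}

\section{Proofs of Theorems \ref{t1} and \ref{t2}}\label{s5}

\begin{proof}[Proof of Theorem \ref{t1}]
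By interior estimates and the compactness of $\partial\Omega$, it suffices to show that each $z\in\partial\Omega$ has a neighborhood in which all balls have property $(\mathrm H_q)$, uniformly, for some $q>p_n$.

\emph{Case 1)} $\Omega\subset\R^3$ is convex. As $r\to0$, the sets $r^{-1}(\Omega-z)$ increase to the tangent cone $K$. By Theorem \ref{t44} and Lemma \ref{l33} with $\mathcal K=\{K\}$ and $\kappa=3/4$, the estimate \eqref{dec} holds for small balls centered at $z$, with some $\kappa'<3/4$.

Let $x_j\in\partial\Omega\setminus\{z\}$ tend to $z$, let $\nu_j$ be an outer unit normal at $x_j$, and let $e_j:=(x_j-z)/|x_j-z|$. Then $\nu_j\cdot e_j\ge0$. If $(\nu,e)$ is a limit point of $(\nu_j,e_j)$, then $\nu$ is a normal at $z$ and $e\in\overline K$, so $\nu\cdot e\le0$. Thus $\nu_j\cdot e_j\to0$.

Let $\varepsilon\in(0,1)$ be as in Lemma \ref{l42}. It follows that, for all $y\ne z$ near $z$, $\Omega$ is $\varepsilon$-cylindrical in $B(y,\varepsilon|y-z|/2)$, in the direction of $y-z$. So Lemma \ref{l42} verifies hypothesis (a) of Lemma \ref{l34} for $S=\{z\}$ and $c=\varepsilon/4$. It remains to choose $q\in(4,5]$ with $\kappa'q<3$.

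\emph{Case 2)} $\Omega$ is a simple polytope. Near $z$, it is an affine image of some $K_k$. An affine change of variables only changes $\mu_0$, and the distortion of balls is handled by a covering. Thus it suffices to show that, for $G=K_k$, all balls have property $(\mathrm H_q)$, uniformly, for some $q>p_n$.

We use induction on $k$, starting from $K_0:=\R^n$. Let $S:=\{0\}\times\R^{n-k}$. For small $c$, the ball $B(y,2c\dist(y,S))$ misses one of the hyperplanes $\{x_j=0\}$, $j\le k$. Hence (a) of Lemma \ref{l34} holds with some $q>p_n$, by induction. Since $p_k\ge p_n$ for $3\le k\le n$, Lemmas \ref{l41} and \ref{l33} with $\kappa=k/p_n$ give (b) with some $\kappa'<k/p_n$. Decreasing $q>p_n$ until $\kappa'q<k$ completes the induction.
\end{proof}

To prove Theorem \ref{t2}, we need the following real-variable lemma. It is the case $\gamma=0$, $p_1=2$ of \cite[Theorem 3.1]{yyy}, and is essentially due to Shen \cite[Theorem 3.4]{sh07}.

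\begin{lemma}\label{l51}
Let $\Omega$ be a bounded Lipschitz domain, $2\le p_2<p<q$, $g\in L^2(\Omega)$ and $f\in L^p(\Omega)$. Let $w\in A_{p/p_2}\cap RH_t$ with $t>(q/p)'$. Assume that, for each ball $B$ with $|B|\le|\Omega|/2$ which is centered on $\partial\Omega$ or satisfies $2B\subset\Omega$, we have $|g|\le|g_B|+|h_B|$ on $2B\cap\Omega$, where
\begin{align*}
\Big(\fint_{2B\cap\Omega}|h_B|^q\Big)^{1/q}&\le C_1\Big(\fint_{8B\cap\Omega}|g|^2\Big)^{1/2}+C_1M_B,\\
\Big(\fint_{2B\cap\Omega}|g_B|^2\Big)^{1/2}&\le\varepsilon\Big(\fint_{8B\cap\Omega}|g|^2\Big)^{1/2}+C_1M_B,
\end{align*}
and $M_B:=\sup_{B'\supset B}(\fint_{B'\cap\Omega}|f|^{p_2})^{1/p_2}$. If $\varepsilon$ is small enough, depending only on $\Omega$, $C_1$, $w$ and the exponents, then
\[
\|g\|_{L^p_w(\Omega)}\lesssim\|g\|_{L^2(\Omega)}+\|f\|_{L^p_w(\Omega)}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $q$ and $r_0$ be as in Theorem \ref{t1}, and fix $q_0\in(p_n,q)$. We first prove (ii). Since $L^p_w(\Omega)\subset L^2(\Omega)$, we may assume, by density, that $\mathbf f$ is bounded. We may also assume that $R\le r_0$. Extend $u$ and $\mathbf f$ by zero.

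Choose $p_2\in(2,p)$ so close to $2$ that $w\in A_{p/p_2}$ and that the Meyers estimate
\[
\Big(\fint_{4B}|\nabla u|^{p_2}\Big)^{1/p_2}\lesssim\Big(\fint_{8B}|\nabla u|^2\Big)^{1/2}+\Big(\fint_{8B}|\mathbf f|^{p_2}\Big)^{1/p_2}
\]
holds (see \cite[Chapter V]{gi}). Let $g:=|\nabla u|$ and $f:=|\mathbf f|+R^{-n/2}\|\nabla u\|_{L^2(\Omega)}$.

If the radius of $B$ exceeds $R/8$, the hypotheses of Lemma \ref{l51} hold with $g_B:=g$ and $h_B:=0$. Otherwise, let $A_0:=\fint_{4B}A\in\mathcal A$, and solve $\dv(A_0\nabla v)=0$ in $4B\cap\Omega$ with $v-u\in W_0^{1,2}(4B\cap\Omega)$. Testing with $u-v$, and using the H\"older inequality and the boundedness of $A$, we get
\[
\Big(\fint_{4B}|\nabla(u-v)|^2\Big)^{1/2}\lesssim\delta_0^{\frac12-\frac1{p_2}}\Big(\fint_{4B}|\nabla u|^{p_2}\Big)^{1/p_2}+\Big(\fint_{4B}|\mathbf f|^2\Big)^{1/2}.
\]
By this, the Meyers estimate and Theorem \ref{t1} applied to $v$, the hypotheses hold with $g_B:=|\nabla(u-v)|$, $h_B:=|\nabla v|$ and $\varepsilon=C\delta_0^{1/2-1/p_2}$. The constants do not depend on $R$. Since $(q_0/p)'>(q/p)'$ and $\|\nabla u\|_{L^2(\Omega)}\lesssim\|\mathbf f\|_{L^p_w(\Omega)}$, Lemma \ref{l51} gives (ii).

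Taking $w\equiv1$ gives (i) for $p\in(2,q_0)$. The case $p=2$ is the Lax--Milgram theorem, and the case $p<2$ follows by duality.
\end{proof}

\section{Proof of Theorem \ref{t3}}\label{s6}

In this section, $n\ge3$ and $K:=K_n$. For $\zeta$ in the tube $K+i\R^n$ and $s\in\C$, let
\[
e^s_\zeta(x):=(\zeta\cdot x)^{-n/2+s},
\]
regarded as an element of $L^2(\Sigma)$. It is holomorphic in $\zeta$ and $s$. Given $\xi_1,\xi_2,\ldots\in K$, put $g_{ij}(s):=\langle e^s_{\xi_j},e^{-\bar s}_{\xi_i}\rangle$. Note that $g_{jj}(s)>0$.

We first solve a finite-dimensional problem. The proof combines a theorem of the alternative, as in \cite{bbp}, with a Hilbert space continuation argument of the kind used for Loewner's theorem (see \cite{sk}).

\begin{lemma}\label{l61}
Let $\sigma>\frac n{2(n-1)}$. Then there exist an $s_0$ with $\re s_0=\sigma$, vectors $\xi_1,\dots,\xi_J\in K$ and a positive definite Hermitian matrix $\mathbf c=(c_{ij})$ such that the matrix $(c_{ij}g_{ij}(s_0))$ is singular.
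\end{lemma}

\begin{proof}
\emph{Step 1. Choice of $s_0$.} On the tube, let
\[
\beta(\zeta):=\max_{x\in\overline\Sigma}\arg(\zeta\cdot x)=\max_j\arg\zeta_j.
\]
Divide the unit circle into $n$ equal arcs $I_j$. Let $h_j$ be holomorphic in the unit disc, with $\im h_j$ the Poisson integral of $\pi\mathbf 1_{I_j}-\pi/2$. Then $Z:=(e^{h_1},\dots,e^{h_n})$ maps the disc into the tube. We have $\beta(Z(0))=\pi/n-\pi/2$, while $\beta\circ Z$ has radial limit $\pi/2$ almost everywhere. Since $2\sigma(1-1/n)>1$, there are $\rho\in(0,1)$ and $\delta\in(0,1)$ such that
\begin{equation}\label{gap}
2\sigma\Big[\fint_{|z|=\rho}\beta(Z(z))-\beta(Z(0))\Big]>\pi+2\delta.
\end{equation}
Fix a convex open set $O$, relatively compact in the tube, which contains $(1,\dots,1)$ and $Z(\{|z|\le\rho\})$.

Let $s_0:=\sigma-i\tau$, $e^+_\zeta:=e_\zeta^{s_0}$ and $e^-_\zeta:=e_\zeta^{-\bar s_0}$. Then
\[
g(\zeta):=\langle e_\zeta^+,e_\zeta^-\rangle=\int_\Sigma e^{2i\sigma\arg(\zeta\cdot x)}\,e^{2\tau\arg(\zeta\cdot x)}|\zeta\cdot x|^{-n}.
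\]
For each $\varepsilon>0$, the measure of $\{x\in\Sigma:\arg(\zeta\cdot x)>\beta(\zeta)-\varepsilon\}$ is bounded below uniformly in $\zeta\in O$. So, as $\tau\to\infty$, the positive weight in this integral concentrates where $\arg(\zeta\cdot x)$ is close to $\beta(\zeta)$, uniformly on $O$. Fix $\tau$ so large that
\begin{equation}\label{arg}
g\ne0\quad\text{and}\quad|\arg(ge^{-2i\sigma\beta})|\le\delta\qquad\text{on }O.
\end{equation}

\emph{Step 2. Separation.} Let $\{\xi_j\}_{j\ge1}$ be dense in a real neighborhood $V\subset O$ of $(1,\dots,1)$. Take $V$ so small that $C^{-1}\le|g_{ij}|\le C$ for all $i,j$, where $g_{ij}:=g_{ij}(s_0)$.

Suppose that the lemma fails. Then, for every $J$, the convex set
\[
\Big\{\Big(\sum_{j\le J}c_{ij}g_{ij}\Big)_{i\le J}:\ \mathbf c\text{ is positive definite}\Big\}\subset\C^J
\]
omits $0$. Hence there is a $d\in\C^J$ with $\max_i|d_i|=1$ such that $\re\sum_{i,j}\bar d_ic_{ij}g_{ij}\ge0$ for all positive semidefinite $\mathbf c$. Taking $c_{ij}=\bar z_iz_j$, we obtain
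\begin{equation}\label{acc}
\re\Big\langle\sum_jz_je^+_{\xi_j},\ \sum_jz_jd_je^-_{\xi_j}\Big\rangle\ge0\qquad\text{for all }z\in\C^J.
\end{equation}
The $2\times2$ minors give $|\bar d_ig_{ij}+d_j\overline{g_{ji}}|^2\le4g_{ii}g_{jj}|d_i||d_j|$. Choosing $i$ with $|d_i|=1$, we see that all $|d_j|$ are bounded below, independently of $J$. A diagonal subsequence yields non-zero numbers $d_j$, $j\ge1$, for which \eqref{acc} holds for every $J$.

\emph{Step 3. Continuation.} By \eqref{acc}, the assignment $e^+_{\xi_j}+d_je^-_{\xi_j}\mapsto e^+_{\xi_j}-d_je^-_{\xi_j}$ extends to a linear contraction $T$ of $L^2(\Sigma)$. The holomorphic functions
\[
\Psi^+(\zeta):=(1-T)e_\zeta^+,\qquad\Psi^-(\zeta):=(1+T)e_\zeta^-
\]
satisfy $\Psi^+(\xi_j)=d_j\Psi^-(\xi_j)$. Thus $\Psi^+\wedge\Psi^-$ vanishes on $V$, and hence on $O$.

The two functions have no common zero in $O$. Indeed, eigenvectors of a contraction for the eigenvalues $1$ and $-1$ are orthogonal, whereas $g\ne0$. So their ratio is a holomorphic map $D$ from $O$ to the Riemann sphere, with $D(\xi_j)=d_j$. Where $D$ is finite, $T(e^+_\zeta+De^-_\zeta)=e^+_\zeta-De^-_\zeta$, and therefore
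\[
\re(\overline Dg)\ge0.
\]
By this inequality and the open mapping theorem, $D$ omits the values $0$ and $\infty$. By \eqref{arg}, the principal argument of $De^{-2i\sigma\beta}$ has modulus at most $\pi/2+\delta$. Thus a continuous branch of $\arg D$ satisfies
\[
|\arg D-2\sigma\beta|\le\pi/2+\delta\qquad\text{on }O.
\]
The function $\arg D\circ Z$ is harmonic, and its mean value property contradicts \eqref{gap}.
\end{proof}

Next we turn this matrix into an elliptic system, by a penalization.

\begin{lemma}\label{l62}
Let $s_0$ be as in Lemma \ref{l61}. Then every neighborhood of $s_0$ contains an eigenvalue, in $K$, of some constant positive definite Hermitian $A$.
\end{lemma}

\begin{proof}
Let $u=(u^1,\dots,u^J)$, where $u^j$ takes values in the complexification of $\xi_j^\perp$. Thus $N=J(n-1)$. Put $\mathcal Du:=(\dv u^j)_{j}\in\C^J$ and, for $\varepsilon>0$, define $A_\varepsilon$ by
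\[
A_\varepsilon\nabla u\cdot\overline{\nabla v}:=\mathbf c^{-1}\mathcal Du\cdot\overline{\mathcal Dv}+\varepsilon\nabla u\cdot\overline{\nabla v}.
\]
Let $Y:=L^2(\Sigma;\C^J)$. Define $P(s):X\to Y$ by $P(s)U:=\mathcal DU_s|_\Sigma$, and let $Q(s):=P(-\bar s)^*$. The pencil of $A_\varepsilon$ is $Q\mathbf c^{-1}P+\varepsilon L$, where $L(s)$ is the pencil of the Laplace operator. Define also $E(s):\C^J\to Y$ and $E^\sharp(s):Y\to\C^J$ by
\[
E(s)z:=(z_je^s_{\xi_j})_j,\qquad E^\sharp(s)y:=\big(\langle y_j,e_{\xi_j}^{-\bar s}\rangle\big)_j.
\]
All these operators are entire in $s$. The matrix $E^\sharp E$ is diagonal and invertible, and $E^\sharp\mathbf cE=M(s):=(c_{ij}g_{ij}(s))$.

The $j$th component of $E^\sharp(s)P(s)U$ is a constant multiple of the integral of $\dv U_s^j$ over the bounded simplex $K\cap\{\xi_j\cdot x=1\}$. The field $U_s^j$ is tangent to this simplex. By Bogovski\u\i's theorem \cite[Section III.3]{ga}, the divergence maps the $W_0^{1,2}$ vector fields on a bounded Lipschitz domain onto the $L^2$ functions of mean zero. Therefore
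\begin{equation}\label{exact}
\operatorname{ran}P(s)=\ker E^\sharp(s)\qquad\text{and, by duality,}\qquad\ker Q(s)=\operatorname{ran}E(s).
\end{equation}
For $\varepsilon\ge0$, define $T_\varepsilon(s):X\times Y\times\C^J\to X^*\times Y\times\C^J$ by
\[
T_\varepsilon(s)(U,y,z):=\big(LU+Qy,\ PU-\mathbf c(Ez+\varepsilon y),\ E^\sharp y\big).
\]

We check that $T_0(0)$ is invertible. The matrix $(g_{ij}(0))$ is a Gram matrix with positive diagonal, so $M(0)$ is positive definite by the Schur product theorem. Given a right-hand side, applying $E^\sharp$ to the second equation determines $z$. By \eqref{exact}, that equation then prescribes $PU$ within the range of $P$. Since $L(0)$ is coercive and $P(0)=Q(0)^*$ has closed range, the first equation determines $U$, and determines $y$ modulo $\operatorname{ran}E$. The third equation fixes $y$.

Hence $T_\varepsilon(0)$ is invertible for small $\varepsilon\ge0$. As $T_\varepsilon(s)-T_\varepsilon(0)$ is compact, $T_\varepsilon(s)$ is Fredholm of index zero, and $T_0(s)$ is invertible outside a discrete set.

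However, $T_0(s_0)$ is not onto, because $E^\sharp$ maps its second component into the range of the singular matrix $M(s_0)$. By Lemma \ref{l32}, for small $\varepsilon>0$, there is an $s$ in the given neighborhood such that $T_\varepsilon(s)$ has a null vector $(U,y,z)\ne0$. By \eqref{exact},
\[
Q\mathbf c^{-1}PU=Q(Ez+\varepsilon y)=-\varepsilon LU.
\]
If $U=0$, then $Ez+\varepsilon y=0$, and applying $E^\sharp$ gives $z=0$ and $y=0$. Thus $U\ne0$, and $s$ is an eigenvalue of $A_\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
After a linear change of variables, $\Omega$ coincides with $K$ near $0$. By Lemmas \ref{l61} and \ref{l62}, some Hermitian system has an eigenvalue $s$ with $\sigma_1:=\re s\in(0,\sigma)$. Then $-\bar s$ is also an eigenvalue. Separating real and imaginary parts, we obtain a real symmetric positive definite $A$ and a solution $v$ in $K$, vanishing on $\partial K\setminus\{0\}$, such that
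\[
\|\nabla v\|_{L^2(B_r\setminus B_{r/2})}=c_1r^{-\sigma_1},\qquad c_1>0.
\]

Let $\chi$ be a smooth cut-off function with small support, equal to $1$ near $0$. Then $\dv(A\nabla(\chi v))\in L^2(\Omega)$. Let $v_0\in W_0^{1,2}(\Omega)$ solve the system with this right-hand side, and put $v_1:=\chi v-v_0$. Then $\dv(A\nabla v_1)=0$ in $\Omega$, and $v_1\ne0$ because $\chi v\notin W^{1,2}(\Omega)$. Choose $\Phi\in C_c^\infty(\Omega)$ with $\int\Phi\cdot v_1=1$, and let $u$ be the corresponding solution.

For small $r$, let $\eta$ be smooth, with $\eta=0$ on $B_{r/2}$, $\eta=1$ outside $B_r$ and $|\nabla\eta|\lesssim1/r$. Test the system for $u$ with $\eta v_1$, test that for $v_1$ with $\eta u$, and subtract. By the symmetry of $A$ and the Poincar\'e inequality,
\[
1=\int\big[A\nabla u\cdot(v_1\otimes\nabla\eta)-A\nabla v_1\cdot(u\otimes\nabla\eta)\big]\lesssim r^{-\sigma_1}\|\nabla u\|_{L^2(\Omega\cap B_r)}.
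\]
This proves \eqref{low}.

If $u\in W^{1,p}(\Omega)$ with $p>p_n$, the H\"older inequality bounds the left-hand side of \eqref{low} by $Cr^{n-2n/p}$. Since $n-2n/p>n/(n-1)$, this is impossible when $\sigma$ is chosen close to $\frac n{2(n-1)}$. As $\Phi$ is the divergence of a bounded field, $(D)_p$ is not solvable. The case $p<p_n'$ follows by duality.
\end{proof}

\section{Proofs of Corollaries \ref{c1}, \ref{c2} and \ref{c3}}\label{s7}

\begin{proof}[Proof of Corollary \ref{c1}]
Add the null Lagrangian $\frac{\mu_0}2[(\operatorname{tr}\xi)^2-\operatorname{tr}(\xi^2)]$ to the quadratic form of $A$. This changes neither the Dirichlet problem nor the oscillation of $A$. Since $|\frac12(\xi+\xi^T)|^2=\frac12|\xi|^2+\frac12\operatorname{tr}(\xi^2)$, the new form is at least $\frac{\mu_0}2|\xi|^2$. Thus Theorem \ref{t2} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
The first assertion follows from Theorem \ref{t2}(i) with $p=4$ and the Morrey embedding. For the second, suppose that the solution in Theorem \ref{t3} belongs to $C^{0,\alpha}(\overline\Omega)$ with $\alpha>1/4$. Then the Caccioppoli inequality bounds the left-hand side of \eqref{low} by $Cr^{1+2\alpha}$. This is impossible if $3/4<\sigma<1/2+\alpha$.
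\end{proof}

\begin{proof}[Proof of Corollary \ref{c3}]
Since $W^{2,2}(\Omega)\subset W^{1,2n/(n-2)}(\Omega)$ and $2n/(n-2)>p_n$, part (i) follows from the last paragraph of the proof of Theorem \ref{t3}.

If $n\ge4$, choose $\sigma$ with $\frac n{n-1}<2\sigma<n-2$. For a bounded $u$, the Caccioppoli inequality would bound the left-hand side of \eqref{low} by $Cr^{n-2}$. Hence the solution $u$ in Theorem \ref{t3} is unbounded. Let $u_0\in C^\infty(\R^n)$ be the convolution of $\Phi$ with the fundamental solution of the system. Then $u_0-u$ has the properties stated in (ii).
\end{proof}

\end{document}
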